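\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,natbib,algorithm,algpseudocode}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{conj}{Conjecture}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\vect}{\mathrm{vec}}
\newcommand{\bfc}[1]{\boldsymbol{\mathcal #1}}
\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\br}{\boldsymbol{r}}

\title{Computational Limits of High-order Tensor SVD\\ via Graph Planted Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
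Computational lower bounds for tensor SVD have relied on conjectures that already concern tensors or hypergraphs. This paper derives such a bound from the ordinary planted clique conjecture alone. We give a polynomial-time reduction, accurate in total variation, that turns a graph with a planted clique into an order-3 tensor with a planted block and independent Gaussian noise. It follows that, in a random 3-uniform hypergraph on $m$ vertices, it is hard to detect a planted set of size at most $m^{1/4-\epsilon}$ and edge density $1/2+m^{-\epsilon}$. This answers the dense-subhypergraph version of an open problem of Luo and Zhang in that range of sizes. It also determines the computational threshold of sparse order-3 tensor PCA there, up to subpolynomial factors. We then prove that high-order tensor SVD has a polynomial statistical-computational gap. For tensors with $N$ entries, order $d$ divisible by three, dimension $p$ and tensor-train rank $r\le N^{1/12}$, the minimax risk is $O(\sigma^2dpr^2\log d)$, while every polynomial-time estimator has risk at least $\sigma^2r^3N^{-\epsilon}$. The same separation holds for estimating high-order Markov chains on two states.
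\end{abstract}

\section{Introduction}\label{sec:intro}

A tensor of high order can be estimated accurately only if it has some low-dimensional structure. A common choice is the tensor-train (TT) format \citep{oseledets2011}, in which $\bfc X\in\bbR^{p_1\times\cdots\times p_d}$ is written as
\begin{equation}\label{eq:TT}
\bfc X_{i_1,\dots,i_d}=G_1(i_1)G_2(i_2)\cdots G_d(i_d),\qquad G_j(i_j)\in\bbR^{r_{j-1}\times r_j},\quad r_0=r_d=1 .
\end{equation}
This representation has $D=\sum_jp_jr_{j-1}r_j$ parameters, which can be far fewer than the number $N=p_1\cdots p_d$ of entries.

\citet{zhou2022} developed the statistical theory of this format. They showed that, under noise of level $\sigma$, their tensor-train orthogonal iteration (TTOI) has squared error $O_d(\sigma^2D)$, and that this rate is minimax optimal. Their upper bound requires a strong signal: the $r_j$th singular value of the $j$th unfolding must exceed a multiple of $\sigma(D^{1/2}+(p_{j+1}\cdots p_d)^{1/2})$. The least squares estimator needs no such condition, but it is not known to be computable in polynomial time. It is natural to ask whether some efficient estimator can dispense with the condition as well.

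The expected answer is no. The usual evidence for such answers is a reduction from hypergraphic planted clique (HPC), an assumption introduced for this purpose by \citet{zhang2018}. For matrix problems the standard assumption is instead planted clique (PC) in an ordinary graph, which has been tested for three decades. PC is at least as hard as HPC, so the tensor assumption is the stronger one. \citet{luo2020} posed the converse direction as an open problem, with the aim of deriving the hardness of tensor problems from PC. The difficulty is that a graph has only quadratically many entries, while a tensor needs cubically many \emph{independent} noisy measurements of the hidden set. In this paper we show how to produce them.

\subsection{Problem Formulation}

Let $\mathcal F_{\bp,\br}$ be the set of tensors of the form \eqref{eq:TT}, that is, those of TT-rank at most $\br=(r_1,\dots,r_{d-1})$. The \emph{high-order tensor SVD model} is
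\begin{equation}\label{eq:model}
\bfc Y=\bfc X+\bfc Z,\qquad \bfc X\in\mathcal F_{\bp,\br},\qquad \bfc Z_{i_1,\dots,i_d}\overset{\text{i.i.d.}}{\sim}N(0,\sigma^2).
\end{equation}
The risk of an estimator is
$$\mathcal R(\widehat{\bfc X})=\sup_{\bfc X\in\mathcal F_{\bp,\br}}\bbE\|\widehat{\bfc X}-\bfc X\|_\F^2 .$$
An estimator is \emph{polynomial-time} if it runs in time polynomial in $N$. It may be randomized, and its output may have any rank.

In the problem $\mathrm{PC}(n,k)$ we observe a graph on $n$ vertices. Under $H_0$ it is drawn from $G(n,1/2)$. Under $H_1$ a uniformly random set of $k$ vertices is in addition made into a clique. The \emph{error} of a test is the sum of its type I and type II error probabilities. Our only hardness assumption is the following.

\begin{conj}[Planted clique]\label{conj:PC}
Along any sequence with $n\to\infty$ and $\limsup\log k/\log n<1/2$, the error of every polynomial-time test for $\mathrm{PC}(n,k)$ has positive limit inferior.
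\end{conj}

We connect the two problems through the \emph{planted subtensor} problem $\mathrm{PT}(m,s,\mu)$. Here we observe an array indexed by the 3-element subsets $I$ of $[m]$, and test
\begin{equation}\label{eq:PT}
H_0:\ Y_I=Z_I\qquad\text{against}\qquad H_1:\ Y_I=\mu\,1_{\{I\subseteq S\}}+Z_I .
\end{equation}
The $Z_I$ are i.i.d.\ $N(0,1)$, and $S$ contains each element of $[m]$ independently with probability $s/m$. This is sparse order-3 tensor PCA. Its binary analogue is the \emph{planted dense subhypergraph} problem $\mathrm{PDS}_3(m,s,\gamma)$. There each triple is a hyperedge independently with probability $1/2$, except that under $H_1$ the triples inside $S$ have probability $1/2+\gamma$.

\subsection{Our Contributions}

First, we reduce a graph problem to a tensor problem. For $k\le n^{1/2}$ and $m\le n^{2/3}$, Theorem \ref{thm:reduction} maps
$$\mathrm{PC}(n,k)\quad\text{to}\quad\mathrm{PT}\Big(m,\ \frac{km}{n},\ \mu\Big),\qquad \mu\asymp\frac{k^2}{n\log^{5/2}n},$$
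with vanishing error in total variation. When $k$ is near $\sqrt n$, every planted triple keeps a signal of nearly constant size. Conjecture \ref{conj:PC} therefore implies that PT and $\mathrm{PDS}_3$ are hard for $s\le m^{1/4-\epsilon}$ and $\mu,\gamma\le m^{-\epsilon}$ (Corollary \ref{cor:hard}). The exponent of $\mu$ is optimal, since the largest entry detects the signal once $\mu\ge C\sqrt{\log m}$.

Second, we answer the question about high-order tensor SVD. Under Conjecture \ref{conj:PC}, polynomial-time estimators have risk cubic in the TT-rank, up to a subpolynomial factor, while the minimax risk is quadratic (Theorem \ref{thm:TT}). The gap is polynomial in $N$ for equal dimensions at order 15, for unequal dimensions at order 9, and for $2\times\cdots\times2$ tensors of growing order. So no improvement of TTOI can remove the signal strength condition altogether. To our knowledge, this is the first polynomial gap for a low-rank tensor model with independent Gaussian noise and no sparsity constraint that rests on PC alone.

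Third, we obtain the same gap for the state aggregatable high-order Markov chains of \citet{zhou2022} (Proposition \ref{prop:markov}).

We do not prove the HPC conjecture itself from PC. Our planted hypergraph is dense rather than complete, and its size stops at $m^{1/4}$ rather than $m^{1/2}$. Section \ref{sec:discussion} explains both restrictions. In particular, a polynomial-time reduction to exact hypergraph cliques would yield an algorithm for PC faster than any known.

\subsection{Related Literature}

The planted clique problem goes back to \citet{jerrum1992}. Efficient algorithms are known for $k\gtrsim\sqrt n$ \citep{alon1998}, and sum-of-squares lower bounds support Conjecture \ref{conj:PC} \citep{barak2019}. The conjecture implies lower bounds for sparse PCA \citep{berthet2013}, submatrix detection \citep{ma2015}, community detection \citep{hajek2015} and many other matrix problems \citep{brennan2018}.

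For tensors, the reductions we know of start from higher-order assumptions. \citet{zhang2018} and \citet{luo2022} use HPC for tensor SVD and tensor clustering. \citet{brennan2020} and \citet{lou2025} use a partite form of HPC for tensor PCA, and \citet{bresler2026} reduce noisy $k$-XOR to tensor PCA. For sparse tensor PCA and planted dense subhypergraphs, lower bounds against low-degree polynomials are given by \citet{choo2021} and \citet{fu2026}. On the algorithmic side, \citet{cai2022} obtain optimal rates in the TT format under signal strength conditions.

The closest link between PC and tensors is the parity tensor of \citet{frieze2008} and \citet{brubaker2009}, whose entries are products of the edge signs of a triangle. Computing its spectral norm would find small planted cliques. Its entries are strongly dependent, however, so it gives no lower bound for a model with independent noise. We use this tensor as a mask in the last step of our reduction.

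Two other ingredients are borrowed. Bits are turned into Gaussians by a rejection kernel \citep{ma2015,brennan2018}. Applying a contraction to these Gaussians and adding noise of complementary covariance is the Bernoulli rotation of \citet{brennan2020}. What is new is the choice of contraction, which is built from the input graph, and the use of the mask to hide the error that this choice creates.

\subsection{Organization}

Section \ref{sec:procedure} describes the reduction, and Section \ref{sec:theory} states its guarantees. Sections \ref{sec:TT} and \ref{sec:markov} treat tensor SVD and Markov chains. Section \ref{sec:discussion} discusses what remains open. The proofs are in Section \ref{sec:proofs}.

\section{Procedure of the Five-Clique Reduction}\label{sec:procedure}

\subsection{Notation and Preliminaries}

We write $\|\cdot\|$ and $\|\cdot\|_\F$ for the spectral and Frobenius norms, $\circ$ for the entrywise product, and $\Psi$ for the standard normal distribution function. Total variation distance and Kullback--Leibler divergence are denoted by $\TV$ and $\KL$. The letter $C$ denotes an absolute constant that may change between occurrences. The $j$th unfolding of a tensor has rows indexed by the first $j$ modes. A tensor lies in $\mathcal F_{\bp,\br}$ exactly when its $j$th unfolding has rank at most $r_j$ for every $j$ \citep{oseledets2011}. We assume $p_j\ge2$ and $r_j\ge1$.

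As is customary in this literature, procedures know the size parameters, perform real arithmetic and draw Gaussian variables. Conjecture \ref{conj:PC} is read in the same model. See \citet{ma2015} for discretization.

A graph is encoded by signs, with $A_{uv}=1$ for an edge and $A_{uv}=-1$ otherwise. For large $n$, set
\begin{equation}\label{eq:constants}
M=\lfloor n/3\rfloor,\qquad L=\log^2n,\qquad \theta=\frac1{5\sqrt{\log n}} .
\end{equation}
Fix disjoint vertex sets $V_0=[m]$, $V_1$ and $V_2$ with $|V_1|=|V_2|=M$. For $I\subseteq V_0$ and $z\in V_1\cup V_2$, let
$$\chi_I(z)=\prod_{a\in I}A_{az}.$$
For a triple $I=\{a,b,c\}\subseteq V_0$, let $\Delta_I=A_{ab}A_{ac}A_{bc}$.

\subsection{Procedure of the Reduction}

Algorithm \ref{alg} has three parts, which read three disjoint sets of edges.

\begin{algorithm}[h]
\caption{Five-Clique Reduction}\label{alg}
\textbf{Input:} the signs $A$ of a graph on $n$ vertices, and an integer $m\le n^{2/3}$
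\begin{algorithmic}[1]
\State \emph{Gaussianization.} For each $(z,w)\in V_1\times V_2$ independently, apply the kernel of Lemma \ref{lm:kernel} to $A_{zw}$. Call the result $B_{zw}$.
\State \emph{Projection.} Form the $\binom m3\times M^2$ matrix
$$\Phi_{I,(z,w)}=\frac{\chi_I(z)\chi_I(w)}{ML}.$$
If $\|\Phi\|>1$, output the zero array and stop. Otherwise draw $\xi\sim N(0,\mathrm{Id}-\Phi\Phi^\top)$ and set $T=\Phi\,\vect(B)+\xi$.
\State \emph{Masking.} Set $Y_I=\Delta_IT_I$ for each triple $I\subseteq V_0$.
\end{algorithmic}
\textbf{Output:} $Y$
\end{algorithm}

\begin{rmk}[Interpretation of the reduction]
Apart from scaling and the added noise,
$$Y_{\{a,b,c\}}\ \propto\ \sum_{z\in V_1,\,w\in V_2}A_{ab}A_{ac}A_{bc}\;A_{az}A_{bz}A_{cz}\;A_{aw}A_{bw}A_{cw}\;B_{zw}.$$
This is a signed count of the five-vertex cliques that contain $\{a,b,c\}$. If $a,b,c$ are planted, about $k^2$ of the $n^2$ terms have positive mean, and the sum has standard deviation about $n$. So each planted triple has signal-to-noise ratio about $k^2/n$, however small $V_0$ is. Taking $V_0$ small makes the $M^2$ variables $B_{zw}$ outnumber the triples, and they then supply independent noise to all of them.
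\end{rmk}

\begin{rmk}[Computational cost]
The matrix $\Phi$ has at most $n^2$ rows and $n^2$ columns. Checking its norm and sampling $\xi$ require only a factorization of $\mathrm{Id}-\Phi\Phi^\top$. The reduction therefore runs in polynomial time.
\end{rmk}

\section{Theoretical Analysis}\label{sec:theory}

\subsection{Three Lemmas}

Each part of Algorithm \ref{alg} is analyzed by one lemma. The first is a standard rejection kernel.

\begin{lemma}[Gaussianization]\label{lm:kernel}
For large $n$ there is a polynomial-time randomized map from $\{\pm1\}$ to $\bbR$ with the following two properties. On input $1$, its output is $N(\theta,1)$. On a uniformly random input, its output is within total variation $n^{-5}$ of $N(0,1)$.
\end{lemma}

The second lemma controls the projection. The rows of $\Phi$ are far from independent, but they satisfy the same norm bound as independent rows, up to logarithms.

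\begin{lemma}[Norm of the projection]\label{lm:norm}
Let $F\subseteq V_0$, $U\subseteq V_1$ and $U'\subseteq V_2$. Suppose the signs $A_{az}$ with $a\in F$ and $z\in U\cup U'$ are independent and uniform. Put $\phi_I=(\chi_I(z)\chi_I(w))_{(z,w)\in U\times U'}$. Then, for $0\le j\le3$,
$$\bbE\,\Big\|\sum_{I\subseteq F,\ |I|=j}\phi_I\phi_I^\top\Big\|\le C\big(m^j+|U||U'|\big)\log^3n .$$
\end{lemma}

The third lemma shows that the mask hides any array with small entries, whatever its structure.

\begin{lemma}[Masking]\label{lm:mask}
Fix $S\subseteq[m]$. Let $A_{ab}=1$ for $a,b\in S$, and let the other signs $A_{ab}$ on $[m]$ be independent and uniform. Let $(W_I)_{I\not\subseteq S}$ be deterministic with $|W_I|\le\eta$, where $m\eta^2\le1/2$. If $Z$ is an independent standard Gaussian array, then
$$\KL\Big((\Delta_IW_I+Z_I)_{I\not\subseteq S}\ \Big\|\ (Z_I)_{I\not\subseteq S}\Big)\le\frac{m^3\eta^4}{2}.$$
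\end{lemma}

\subsection{From Planted Clique to Planted Subtensor}

\begin{thm}[Graph-to-tensor reduction]\label{thm:reduction}
Let $1\le k\le n^{1/2}$ and $3\le m\le n^{2/3}$, and define
$$\mu_{n,k}=\frac{\theta k^2M}{Ln^2}\asymp\frac{k^2}{n\log^{5/2}n}.$$
Run Algorithm \ref{alg} on an instance of $\mathrm{PC}(n,k)$. Under each of $H_0$ and $H_1$, its output is within total variation $C/\log n$ of the corresponding hypothesis of $\mathrm{PT}(m,km/n,\mu_{n,k})$. Under $H_1$ this holds jointly for $(S,Y)$, where $S$ is the intersection of the planted clique with $V_0$.
\end{thm}

The theorem is unconditional. It is proved in Section \ref{sec:pf-reduction}.

\begin{rmk}[Proof sketch of Theorem \ref{thm:reduction}]
Given the clique and $\Phi$, the array $T$ is Gaussian with identity covariance. Its mean is zero under $H_0$. Under $H_1$ its mean is close to $\mu_{n,k}$ on the planted triples. On the other triples the mean is an unwanted array with entries of size at most $\eta=o(n^{-1/2})$. The Frobenius norm of this array can be polynomially large, so it cannot be ignored. After masking it becomes undetectable, because $m^3\eta^4\to0$.
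\end{rmk}

\begin{cor}[Hardness of planted subtensors and subhypergraphs]\label{cor:hard}
Assume Conjecture \ref{conj:PC} and fix $\epsilon\in(0,1/4)$. Let $m\to\infty$ with
$$1\le s\le m^{1/4-\epsilon},\qquad 0\le\mu\le m^{-\epsilon},\qquad 0\le\gamma\le m^{-\epsilon}.$$
Then the error of every polynomial-time test for $\mathrm{PT}(m,s,\mu)$, or for $\mathrm{PDS}_3(m,s,\gamma)$, has positive limit inferior.
\end{cor}

\begin{rmk}[Interpretation of Corollary \ref{cor:hard}]
Let $s=m^\alpha$ with $0<\alpha<1/4$. Scanning over all subsets detects the signal once $\mu\gg\sqrt{\log m}/s$. The largest entry detects it once $\mu\ge C\sqrt{\log m}$. Corollary \ref{cor:hard} says that the second test is optimal among efficient tests, up to a factor $m^{o(1)}$. A conclusion of this kind was previously obtained from HPC \citep{luo2022}. If PC is assumed hard for all $k=o(\sqrt n)$, the same proof gives hardness for $s\le m^{1/4}/\log m$ and $\mu,\gamma\le\log^{-3}m$.
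\end{rmk}

\section{Computational Limits for the Tensor-Train Spiked Tensor Model}\label{sec:TT}

We first record the statistical benchmark. It follows from a known covering argument \citep{rauhut2017,qin2024}, and we include the short proof.

\begin{prop}[Statistical upper bound]\label{prop:LS}
Suppose the entries of $\bfc Z$ in \eqref{eq:model} are independent, centered and $\sigma$-sub-Gaussian. Then the least squares estimator over $\mathcal F_{\bp,\br}$ has risk at most $C\sigma^2D\log(ed)$.
\end{prop}

For fixed $d$ this matches the minimax lower bound of \citet[Theorem 4.2]{zhou2022}, under their conditions on the ranks. The next theorem shows that efficient estimators can do polynomially worse.

\begin{thm}[Computational lower bound]\label{thm:TT}
Assume Conjecture \ref{conj:PC}, and fix $\epsilon\in(0,1)$ and $C_0>0$. Consider a sequence of models \eqref{eq:model}, in which $d$ may vary, together with integers $m\to\infty$ and $r$ such that $N\le m^{C_0}$ and $1\le r\le m^{1/4}$. Suppose that, for some $0<a<b<d$,
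\begin{equation}\label{eq:blocks}
\min\{p_1\cdots p_a,\ \ p_{a+1}\cdots p_b,\ \ p_{b+1}\cdots p_d\}\ge m,\qquad r_j\ge r\ \text{ for all }j\notin\{a,b\}.
\end{equation}
Then every polynomial-time estimator satisfies, for all sufficiently large $m$,
$$\mathcal R(\widehat{\bfc X})\ge\sigma^2r^3m^{-\epsilon}.$$
\end{thm}

\begin{cor}[Statistical-computational gap]\label{cor:gap}
Assume Conjecture \ref{conj:PC} and fix $\epsilon>0$. Let $d$ be a multiple of three, let all dimensions equal $p$, and let all ranks equal $r\le N^{1/12}$. As $N=p^d\to\infty$, every polynomial-time estimator $\widehat{\bfc X}$ eventually satisfies
$$\mathcal R(\widehat{\bfc X})\ge\sigma^2r^3N^{-\epsilon},\qquad\text{whereas}\qquad\inf_{\widetilde{\bfc X}}\mathcal R(\widetilde{\bfc X})\le C\sigma^2dpr^2\log d .$$
For $r=\lfloor N^{1/12}\rfloor$, the ratio of the two risks is eventually at least $N^{1/12-1/d-\epsilon}$.
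\end{cor}

The ratio is a positive power of $N$ once $d\ge15$. For $p=2$ and $d\to\infty$ it is at least $N^{1/12-o(1)}$. Unequal dimensions give a gap at order nine. Take $\bp$ to be three copies of $(t^5,t^2,t^5)$, and take $\br=(r,r,1,r,r,1,r,r)$ with $r=t^3$. Then $D=9t^8$, while Theorem \ref{thm:TT} with $m=t^{12}$ gives the lower bound $\sigma^2t^{9-\epsilon}$.

\begin{rmk}[Interpretation of Theorem \ref{thm:TT}]
A vector with $r$ nonzero entries has TT-rank at most $r$ under any reshaping. An outer product of such vectors, placed on consecutive blocks of modes, still has TT-rank at most $r$. A planted submatrix is a product of two such vectors. Its squared norm is about $r^2$, which does not exceed $D$, so matrix hardness gives no gap in this way. A planted subtensor has squared norm about $r^3$ at the same TT-rank, and this difference is the gap.

Sparsity is only a device of the proof. The model \eqref{eq:model} is invariant under an orthogonal change of basis in each mode.
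\end{rmk}

\section{Computational Limits for High-order Markov Chains}\label{sec:markov}

Consider a Markov chain of order $d-1$ on the states $\{1,2\}$. Its transition tensor $\bfc P$ has entries $\bbP(i_d\mid i_1,\dots,i_{d-1})$. The chain is state aggregatable in the sense of \citet{zhou2022} when $\bfc P$ has low TT-rank. In their generative setting, we observe $\ell$ independent draws of the next state for each of the $2^{d-1}$ histories.

\begin{prop}\label{prop:markov}
Fix $\epsilon\in(0,1/4)$ and $C_0>0$. Let $d-1=3t$ and $m=2^t\to\infty$, with $m^\epsilon\le r\le m^{1/4}$ and $1\le\ell\le m^{C_0}$. Consider the supremum of $\bbE\|\widehat{\bfc P}-\bfc P\|_\F^2$ over all transition tensors whose TT-ranks are at most $r$.
\begin{enumerate}
\item[(i)] For some estimator, this supremum is at most $Cdr^2\log(d)/\ell$.
\item[(ii)] Under Conjecture \ref{conj:PC}, for every estimator running in time polynomial in $m$, it is eventually at least $r^3m^{-\epsilon}/\ell$.
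\end{enumerate}
\end{prop}

\section{Discussions}\label{sec:discussion}

We have shown that the hardness of a planted problem on graphs implies the hardness of planted problems on 3-uniform hypergraphs and of high-order tensor SVD. Three limitations remain.

\emph{Exact cliques.} By a first moment bound, a random 3-uniform hypergraph on $m$ vertices has, with probability tending to one, no clique on $\lceil3\sqrt{\log_2m}\rceil$ vertices. Exhaustive search therefore detects any larger planted clique in time $\exp(O(\log^{3/2}m))$. A polynomial-time reduction from $\mathrm{PC}(n,n^{1/2-\epsilon})$ to such an HPC instance would solve the former in time $n^{O(\sqrt{\log n})}$, whereas the best known algorithms take time $n^{\Theta(\log n)}$. Unless PC has such a faster algorithm, the target problem must be weakened. Corollary \ref{cor:hard} weakens the edge density.

\emph{Size and order.} The matrix $\Phi$ has fewer than $n^2$ columns, and its norm is small only if it has at most about $n^2$ rows. This forces $m^3\le n^{2+o(1)}$, and hence $s\le m^{1/4+o(1)}$. It also rules out order four, since a planted set of polynomial size needs $m\ge n^{1/2+\Omega(1)}$. These are limits of the present method. We do not know whether PC alone implies hardness up to $s=m^{1/2-\epsilon}$.

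\emph{Small ranks.} Corollary \ref{cor:gap} gives a gap only when $r$ exceeds $p$, so it does not cover rank-one tensor PCA. We also do not claim that $r^3$ is the exact polynomial-time rate. For even $d$, truncating the SVD of the middle unfolding has risk $O(\sigma^2r\sqrt N)$, which is well above our lower bound.

\section{Proofs}\label{sec:proofs}

Throughout, $n$ and $m$ are taken to be sufficiently large where needed.

\subsection{Proof of Theorem \ref{thm:reduction}}\label{sec:pf-reduction}

Let $K$ be the planted clique, with $K=\emptyset$ under $H_0$. Put
$$S=K\cap V_0,\qquad R_1=K\cap V_1,\qquad R_2=K\cap V_2 .$$
Under $H_1$, $|S|$ is hypergeometric with mean $km/n\le n^{1/6}$, and each $|R_i|$ is hypergeometric with mean $kM/n$. The Chernoff and Hoeffding bounds hold for sampling without replacement \citep{hoeffding1963}. So, with probability at least $1-C/n$,
\begin{equation}\label{eq:goodK}
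|S|\le2n^{1/6},\qquad \big||R_i|-kM/n\big|\le\sqrt{k\log n}\quad(i=1,2).
\end{equation}
In Steps 1--4 we condition on $K$, and under $H_1$ we assume that it satisfies \eqref{eq:goodK}. All edge signs are then independent. Those inside $K$ equal $1$, and the others are uniform.

\medskip\noindent\textbf{Step 1: the norm test passes.}
Partition the columns of $\Phi$ into
$$\Omega_0=(V_1\setminus R_1)\times(V_2\setminus R_2),\qquad\Omega_1=R_1\times V_2,\qquad\Omega_2=(V_1\setminus R_1)\times R_2 .$$
Write $\Phi_0,\Phi_1,\Phi_2$ for the corresponding submatrices, so that $\|\Phi\|^2\le\sum_i\|\Phi_i\|^2$.

All the signs that enter $\Phi_0$ are uniform. Lemma \ref{lm:norm} with $F=V_0$ and $j=3$, together with $m^3\le n^2$, gives
$$\bbE\|\Phi_0\|^2\le\frac{C(m^3+M^2)\log^3n}{M^2L^2}\le\frac C{\log n}.$$

Now let $i\in\{1,2\}$, so that $|\Omega_i|\le kM$. Group the rows of $\Phi_i$ according to $J=I\cap S$. Within one group, $\phi_I=\phi_J\circ\phi_{I\setminus J}$. The factor $\phi_J$ only changes the signs of columns, so it does not affect the norm of the group. The sets $I\setminus J$ range over the subsets of $F=V_0\setminus S$ of size $3-|J|$, and every edge at a vertex of $F$ is uniform. Hence Lemma \ref{lm:norm} applies to each group. The squared norm of $\Phi_i$ is at most the sum of the squared norms of its groups, so
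$$\bbE\|\Phi_i\|^2\le\frac{C\log^3n}{M^2L^2}\sum_{h=0}^3|S|^h\big(m^{3-h}+kM\big)\le\frac{C\log^3n}{M^2L^2}\Big(m^3+(1+|S|)^3kM\Big)\le\frac C{\log n}.$$
The last inequality uses $(1+|S|)^3k\le Cn$. By Markov's inequality,
\begin{equation}\label{eq:normpass}
\bbP(\|\Phi\|>1)\le C/\log n .
\end{equation}

\medskip\noindent\textbf{Step 2: the output is conditionally Gaussian.}
The edges between $V_1$ and $V_2$ are used only to form $B$. By Lemma \ref{lm:kernel}, at a cost of $M^2n^{-5}$ in total variation, we may assume that
$$B=\theta\,1_{R_1}1_{R_2}^\top+G,$$
where $G$ is a standard Gaussian matrix independent of the edges that meet $V_0$.

Condition on the edges that meet $V_0$, and suppose $\|\Phi\|\le1$. Then $T$ is Gaussian with covariance $\Phi\Phi^\top+(\mathrm{Id}-\Phi\Phi^\top)=\mathrm{Id}$. Its mean is
\begin{equation}\label{eq:W}
W_I=\frac\theta{ML}\Big(\sum_{z\in R_1}\chi_I(z)\Big)\Big(\sum_{w\in R_2}\chi_I(w)\Big).
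\end{equation}
Multiplying coordinates by fixed signs preserves the covariance, so $Y\sim N(\Delta\circ W,\mathrm{Id})$.

Define $W$ by \eqref{eq:W} whether or not $\|\Phi\|\le1$, and let
$$Y^\star=\Delta\circ W+Z,$$
where $Z$ is an independent standard Gaussian array. By \eqref{eq:normpass}, the laws of $Y$ and $Y^\star$ are within total variation $C/\log n$. Under $H_0$ we have $W=0$, which proves the theorem in that case. From now on we work under $H_1$.

\medskip\noindent\textbf{Step 3: the planted triples.}
If $I\subseteq S$, then $\Delta_I=1$ and $\chi_I(z)=1$ for all $z\in R_1\cup R_2$. Hence
$$Y_I^\star=\mu'+Z_I,\qquad\mu'=\frac{\theta|R_1||R_2|}{ML}.$$
These coordinates are independent of the other coordinates of $Y^\star$. By \eqref{eq:goodK} and $|R_i|\le k$,
$$|\mu'-\mu_{n,k}|\le\frac{2\theta k\sqrt{k\log n}}{ML}\le\frac{Ck^{3/2}}{nL}.$$
Replacing $\mu'$ by $\mu_{n,k}$ on all planted triples therefore costs, in total variation, at most
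$$|S|^{3/2}\,|\mu'-\mu_{n,k}|\le\frac{Cn^{1/4}n^{3/4}}{nL}=\frac C{\log^2n}.$$

\medskip\noindent\textbf{Step 4: the other triples.}
If $I\not\subseteq S$, then $I$ contains a vertex outside $K$. The signs $\chi_I(z)$, $z\in R_1\cup R_2$, are therefore independent and uniform. By Hoeffding's inequality, each sum in \eqref{eq:W} exceeds $\sqrt{6k\log n}$ in absolute value with probability at most $2n^{-3}$. There are at most $n^2$ triples. So, with probability at least $1-4/n$,
$$\max_{I\not\subseteq S}|W_I|\le\eta:=\frac{6\theta k\log n}{ML}\le\frac C{\sqrt n\,\log^{3/2}n}.$$
Note that $m\eta^2\le1/2$ and $m^3\eta^4\le C/\log^6n$.

The array $W$ depends only on the edges between $V_0$ and $V_1\cup V_2$, while $\Delta$ depends only on the edges inside $V_0$. We may thus condition on $W$ and apply Lemma \ref{lm:mask}. By Pinsker's inequality, $(Y_I^\star)_{I\not\subseteq S}$ is within total variation $C/\log^3n$ of a standard Gaussian array.

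\medskip\noindent\textbf{Step 5: the law of $S$.}
We have shown that, for every $K$ satisfying \eqref{eq:goodK}, the conditional law of $Y$ is within $C/\log n$ of the law of $(\mu_{n,k}1_{\{I\subseteq S\}}+Z_I)_I$. It remains to identify the law of $S$.

The indicators $1_{\{a\in K\}}$, $a\in V_0$, are $m$ draws without replacement from an urn with $k$ ones and $n-k$ zeros. For an urn with two colors, this law is within total variation $4m/n$ of the law of draws with replacement \citep[Theorem 4]{diaconis1980}. The latter are i.i.d.\ Bernoulli$(k/n)$, and $4m/n\le4n^{-1/3}$. Adding the errors completes the proof.\qed

\subsection{Proof of Corollary \ref{cor:hard}}

Let $\rho=s/m$, and choose
$$k=\lfloor m^{-\epsilon/2}/\rho\rfloor,\qquad n=\lceil k/\rho\rceil .$$
Then $n\asymp m^{2-\epsilon/2}/s^2$. Since $1\le s\le m^{1/4-\epsilon}$, we have $m^{3/2}\le n\le m^2$ for large $m$. Also $k^2/n\asymp m^{-\epsilon/2}$. This has two consequences. First, $k\le Cn^{1/2-\epsilon/8}$, so Conjecture \ref{conj:PC} applies to $\mathrm{PC}(n,k)$. Second, $\mu_{n,k}\ge3m^{-\epsilon}$ for large $m$.

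Apply Theorem \ref{thm:reduction}. Since $|k/n-\rho|\le\rho/n$, changing the inclusion probability of $S$ from $k/n$ to $\rho$ costs at most $m\rho/n\to0$ in total variation. Given any $\mu\le\mu_{n,k}$, put $\tau=\mu/\mu_{n,k}$ and replace $Y$ by $\tau Y+\sqrt{1-\tau^2}\,Z'$, where $Z'$ is fresh standard Gaussian noise. Under each hypothesis, the result is within $o(1)$ of $\mathrm{PT}(m,s,\mu)$. A polynomial-time test for this problem thus gives one for $\mathrm{PC}(n,k)$ with the same error up to $o(1)$.

For $\mathrm{PDS}_3$, choose $\mu$ with $\Psi(\mu)=1/2+\gamma$. Then $\mu\le3m^{-\epsilon}$ for large $m$, so the preceding construction applies. Declare $I$ to be a hyperedge when $Y_I>0$.\qed

\subsection{Proof of Theorem \ref{thm:TT} and Corollary \ref{cor:gap}}\label{sec:pf-TT}

By scaling, take $\sigma=1$. The class $\mathcal F_{\bp,\br}$ contains a line, so every estimator has risk at least $1$. Suppose that a polynomial-time estimator has risk below $r^3m^{-\epsilon}$ along a subsequence. Along it we must have $r^3>m^\epsilon$. Define
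$$s=r\,m^{-\epsilon/6},\qquad\mu=m^{-\epsilon/6},\qquad\lambda^2=\frac{\mu^2s^3}{16}=\frac{r^3m^{-5\epsilon/6}}{16}.$$
Then $s\to\infty$ and $\lambda\to\infty$, and $2s+1\le r$ for large $m$. Moreover the risk is $o(\lambda^2)$.

For large $m$ we have $3s\le(3m)^{1/4-\epsilon/7}$ and $\mu\le(3m)^{-\epsilon/7}$. So Corollary \ref{cor:hard} applies to $\mathrm{PT}(3m,3s,\mu)$. We construct a polynomial-time test for this problem whose error tends to zero.

\medskip\noindent\textbf{Embedding.}
Split $[3m]$ into three parts of size $m$, and keep only the triples with one element in each part. By \eqref{eq:blocks}, we can identify the $h$th part with $m$ distinct multi-indices of the $h$th block of modes. This places the retained observations in distinct entries of a $p_1\times\cdots\times p_d$ tensor. Fill the remaining entries with fresh $N(0,1)$ noise, and call the result $\bfc Y$.

Then $\bfc Y$ is pure noise under $H_0$. Under $H_1$ it has independent $N(0,1)$ noise and mean
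$$\mu\,u_1\otimes u_2\otimes u_3 ,$$
where $u_h$ is a $0/1$ tensor on the $h$th block. The number $s_h$ of ones in $u_h$ is Binomial$(m,s/m)$. With probability tending to one,
\begin{equation}\label{eq:sizes}
s/2\le s_h\le2s\qquad(h=1,2,3).
\end{equation}
The $a$th and $b$th unfoldings of $u_1\otimes u_2\otimes u_3$ have rank at most one. An unfolding that cuts through the $h$th block has the same rank as the corresponding unfolding of $u_h$, which is at most $s_h$. Under \eqref{eq:sizes} the mean therefore lies in $\mathcal F_{\bp,\br}$.

\medskip\noindent\textbf{The test.}
Draw a fresh standard Gaussian tensor $\bfc Z'$ and put $\bfc Y^\pm=(\bfc Y\pm\bfc Z')/\sqrt2$. Given $S$, these two tensors are independent and have standard Gaussian noise. Their common mean is $0$ under $H_0$, and under $H_1$ it is
$$\bfc X=\frac\mu{\sqrt2}\,u_1\otimes u_2\otimes u_3 .$$
Compute $\widehat{\bfc X}$ from $\bfc Y^+$, and reject $H_0$ if
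\begin{equation}\label{eq:test}
\langle\widehat{\bfc X},\bfc Y^-\rangle>\frac\lambda4\,\|\widehat{\bfc X}\|_\F .
\end{equation}
This takes polynomial time because $N\le m^{C_0}$.

Under $H_0$, $\bfc Y^-$ is pure noise and is independent of $\widehat{\bfc X}$. The rejection probability is at most $\Psi(-\lambda/4)\to0$.

Under $H_1$ and \eqref{eq:sizes}, we have $\bfc X\in\mathcal F_{\bp,\br}$ and $\|\bfc X\|_\F\ge\lambda$. Since the risk is $o(\lambda^2)$, Markov's inequality gives $\|\widehat{\bfc X}-\bfc X\|_\F\le\|\bfc X\|_\F/2$ with probability tending to one. On this event $\widehat{\bfc X}\ne0$, and its angle with $\bfc X$ is at most $\pi/6$. Hence $\langle\widehat{\bfc X},\bfc X\rangle\ge\frac\lambda2\|\widehat{\bfc X}\|_\F$, and \eqref{eq:test} holds with conditional probability at least $\Psi(\lambda/4)\to1$.

The error of the test tends to zero along the subsequence. This contradicts Corollary \ref{cor:hard} and proves the theorem.

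For Corollary \ref{cor:gap}, apply the theorem with $a=d/3$, $b=2d/3$ and $m=N^{1/3}$. The upper bound is Proposition \ref{prop:LS} with $D\le dpr^2$. The bound on the ratio follows because $p=N^{1/d}$, $d\log d=N^{o(1)}$, and $\epsilon$ is arbitrary.\qed

\subsection{Proof of Proposition \ref{prop:LS}}

Put $r_j'=2r_j$ for $0<j<d$, and $r_0'=r_d'=1$. Let $\mathcal U$ be the set of tensors $\bfc U$ of the form
$$\vect(\bfc U)=(\mathrm{Id}_{p_2\cdots p_d}\otimes Q_1)(\mathrm{Id}_{p_3\cdots p_d}\otimes Q_2)\cdots Q_d,\qquad Q_j\in\bbR^{(r_{j-1}'p_j)\times r_j'},\quad\|Q_j\|\le1 .$$
By TT-SVD, with zero padding where the ranks are smaller, $\mathcal U$ contains every tensor of Frobenius norm at most one and TT-rank at most $2\br$ (\citealp{oseledets2011}; \citealp[Lemma 3.1]{zhou2022}).

The least squares estimator exists because $\mathcal F_{\bp,\br}$ is closed. Its error $\bfc E=\widehat{\bfc X}-\bfc X$ has TT-rank at most $2\br$ and satisfies $\|\bfc E\|_\F^2\le2\langle\bfc Z,\bfc E\rangle$. Hence
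$$\|\bfc E\|_\F\le2\sup_{\bfc U\in\mathcal U}\langle\bfc Z,\bfc U\rangle .$$
Moving each $Q_j$ by at most $\delta/d$ in spectral norm, within its unit ball, moves $\bfc U$ by at most $\delta$ in Frobenius norm. The matrices $Q_j$ have at most $4D$ entries in total. So $\mathcal U$ has a $\delta$-net of size at most $(3d/\delta)^{4D}$ for $0<\delta\le1$. Dudley's inequality in its tail form \citep[Section 8.1]{vershynin2018} now gives
$$\bbE\Big(\sup_{\bfc U\in\mathcal U}\langle\bfc Z,\bfc U\rangle\Big)^2\le C\sigma^2\Big(\int_0^1\sqrt{4D\log(3d/\delta)}\,d\delta\Big)^2\le C\sigma^2D\log(ed).\qed$$

\subsection{Proof of Proposition \ref{prop:markov}}

(i) The slice $\bfc P_{\cdot,1}$ is a tensor of order $d-1$ with TT-ranks at most $r$. Its empirical version has independent, centered, $(2\sqrt\ell)^{-1}$-sub-Gaussian errors. Apply Proposition \ref{prop:LS} to this slice, and estimate the other slice by subtracting from one.

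(ii) Suppose the bound fails along a subsequence. Use the construction of Section \ref{sec:pf-TT} on $d-1$ binary modes, split into three blocks of $t$ modes, with the same $s$, $\mu$ and $\lambda$.

Take an orthogonal $\ell\times\ell$ matrix whose first column has all entries $\ell^{-1/2}$. Apply it to $\bfc Y^+$ together with $\ell-1$ fresh standard Gaussian tensors. This gives $\ell$ conditionally independent tensors with mean $\bfc X/\sqrt\ell$ and standard Gaussian noise. In each of them, record state $1$ where the entry is positive and state $2$ elsewhere. Under $H_1$ we obtain exactly $\ell$ draws per history from
$$\bfc P=\tfrac12\,\boldsymbol 1+\gamma\,u_1\otimes u_2\otimes u_3\otimes(1,-1),\qquad\gamma=\Psi\big(\mu/\sqrt{2\ell}\big)-\tfrac12\asymp\mu/\sqrt\ell ,$$
where $\boldsymbol 1$ is the all-ones tensor. Under \eqref{eq:sizes}, the TT-ranks of $\bfc P$ are at most $2s+1\le r$.

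From the estimator $\widehat{\bfc P}$, form
$$\widehat{\bfc X}=\frac\mu{\sqrt2\,\gamma}\Big(\widehat{\bfc P}_{\cdot,1}-\tfrac12\boldsymbol 1\Big).$$
Then $\bbE\|\widehat{\bfc X}-\bfc X\|_\F^2\le C\ell\,\bbE\|\widehat{\bfc P}-\bfc P\|_\F^2=o(\lambda^2)$. Given $S$, the estimate $\widehat{\bfc X}$ is independent of $\bfc Y^-$. The test \eqref{eq:test} therefore has vanishing error, as before, which contradicts Corollary \ref{cor:hard}.\qed

\subsection{Proofs of the Lemmas}

\begin{proof}[Proof of Lemma \ref{lm:kernel}]
Let $f_t$ be the density of $N(t,1)$. On input $1$, sample from $f_\theta$. On input $-1$, sample from the density $g$ proportional to $(2f_0-f_\theta)_+$.

The inequality $f_\theta(x)>2f_0(x)$ implies $x>(\log2)/\theta$, and $(5\log2)^2/2>6$. So, for large $n$,
$$\delta:=\int(f_\theta-2f_0)_+\le\bbP\big(N(\theta,1)>(\log2)/\theta\big)\le n^{-5}.$$
The normalizing constant of $g$ is $1+\delta$, so $\|g-(2f_0-f_\theta)\|_1\le2\delta$. Hence $\frac12(f_\theta+g)$ is within total variation $\delta/2$ of $f_0$.

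To sample from $g$, draw $x\sim f_0$ and accept it with probability $(1-f_\theta(x)/(2f_0(x)))_+$. Each trial succeeds with probability at least $1/2$. Stopping after $n$ trials adds an error of at most $2^{-n}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:norm}]
Let $q=|U||U'|$. We may assume $q\ge1$. We use the matrix Chernoff inequality \citep[Theorem 5.1.1]{tropp2015}: if $X_a$ are independent positive semidefinite $q\times q$ matrices with $\|X_a\|\le\beta$, then
\begin{equation}\label{eq:chernoff}
\bbE\Big\|\sum_aX_a\Big\|\le(e-1)\Big\|\sum_a\bbE X_a\Big\|+\beta\log q .
\end{equation}
The vectors $\phi_a:=\phi_{\{a\}}$, $a\in F$, are independent and have entries $\pm1$. Since $U$ and $U'$ are disjoint, $\bbE\phi_a\phi_a^\top=\mathrm{Id}$.

The case $j=0$ concerns the all-ones matrix $\Gamma_0$, whose norm is $q$. For $j\ge1$, fix disjoint sets $F_1,\dots,F_j\subseteq F$ and define
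$$\Gamma_i=\sum_{a\in F_i}\diag(\phi_a)\,\Gamma_{i-1}\,\diag(\phi_a),\qquad i=1,\dots,j .$$
Thus $\Gamma_j$ is the sum of $\phi_I\phi_I^\top$ over the sets $I$ with one element in each of $F_1,\dots,F_j$.

Given $\Gamma_{i-1}$, the summands of $\Gamma_i$ are independent and positive semidefinite. Each has norm $\|\Gamma_{i-1}\|$. Each has mean equal to the diagonal part of $\Gamma_{i-1}$, which is $|F_1|\cdots|F_{i-1}|\,\mathrm{Id}$. By \eqref{eq:chernoff} and $q\le n^2$,
$$\bbE\|\Gamma_i\|\le2m^i+2\log n\cdot\bbE\|\Gamma_{i-1}\| .$$
Iterating at most three times gives $\bbE\|\Gamma_j\|\le C(m^j+q)\log^3n$.

Finally, assign each element of $F$ to one of $F_1,\dots,F_j$ independently and uniformly. A given set of size $j$ then appears in $\Gamma_j$ with probability $j!/j^j\ge2/9$. So the matrix in the lemma is $j^j/j!$ times the average of $\Gamma_j$ over this assignment. Convexity of the norm finishes the proof.
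\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:mask}]
Relabel so that $S=\{1,\dots,|S|\}$. Then $I\not\subseteq S$ exactly when $\max I>|S|$. Write $Y_I=\Delta_IW_I+Z_I$, and for $c>|S|$ consider the slice
$$Y^{(c)}=(Y_{\{a,b,c\}})_{a<b<c}.$$
Let $\mathcal H_c$ be the $\sigma$-field generated by $(A_{ab})_{a<b<c}$ and $(Z_I)_{\max I<c}$. All earlier slices are $\mathcal H_c$-measurable. The reference law is a product measure. So the chain rule and convexity of $\KL$ bound the divergence in the lemma by
\begin{equation}\label{eq:chain}
\sum_{c>|S|}\bbE\,\KL\big(\mathrm{Law}(Y^{(c)}\mid\mathcal H_c)\,\big\|\,N(0,\mathrm{Id})\big).
\end{equation}

Since $c\notin S$, the signs $v_a=A_{ac}$, $a<c$, are independent, uniform, and independent of $\mathcal H_c$. Given $\mathcal H_c$, the slice $Y^{(c)}$ is therefore a mixture of Gaussians with identity covariance and mean
$$x(v)=\big(A_{ab}W_{\{a,b,c\}}v_av_b\big)_{a<b<c}.$$
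Let $v'$ be an independent copy of $v$, and let $\zeta=v\circ v'$, which is again a vector of independent uniform signs. The $\chi^2$-divergence of the mixture from $N(0,\mathrm{Id})$ satisfies
$$1+\chi^2=\bbE\,e^{\langle x(v),x(v')\rangle}=\bbE\exp\Big(\sum_{a<b<c}W_{\{a,b,c\}}^2\,\zeta_a\zeta_b\Big).$$

Every mixed moment of $\zeta$ is $0$ or $1$. Expanding the exponential shows that the right side is nondecreasing in each nonnegative coefficient. We may thus extend $\zeta$ to $m$ independent signs and raise all the coefficients to $\eta^2$. Put $y=m\eta^2\le1/2$ and let $g\sim N(0,1)$. Then
$$1+\chi^2\le e^{-y/2}\,\bbE\exp\Big(\frac{\eta^2}2\Big(\sum_{a\le m}\zeta_a\Big)^2\Big)=e^{-y/2}\,\bbE\cosh^m(\eta g)\le\frac{e^{-y/2}}{\sqrt{1-y}}\le e^{y^2/2}.$$
Since $\KL\le\log(1+\chi^2)$, each of the at most $m$ terms of \eqref{eq:chain} is at most $m^2\eta^4/2$.
\end{proof}

\end{document}
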